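\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
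\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\title[Irregular classes and non-abelian Hodge theory]{Irregular classes and non-abelian Hodge theory in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a non-abelian Hodge theorem in characteristic \(p\) for connections on curves with arbitrary irregular singularities, extending the logarithmic theorem of Barz. There is no restriction on \(p\), on the rank, or on the formal type; in particular, wildly ramified and inseparable types are allowed. The correspondence holds over the whole Hitchin base attached to a finite set of irregular classes, and it can be normalized to preserve semistability. We also show that the correspondence is false if one merely bounds the order of the poles.
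\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field \(k\) of characteristic \(p>0\), a smooth proper connected curve \(X\) of genus \(g\) over \(k\), a finite set \(D\) of closed points, and a rank \(r\geq 1\). Put \(U=X\setminus D\). Primes denote Frobenius twists over \(k\), and \(F:X\to X'\) is the relative Frobenius.

Barz \cite{barz} showed that the stack of connections with \emph{logarithmic} poles along \(D\) is a twisted form, over the Hitchin base, of the stack of logarithmic Higgs bundles on the \(p\)-th root stack of \((X',D')\). In this article we allow arbitrary poles. Over \(\mathbb{C}\), one would begin by fixing the exponential factors of the Levelt--Turrittin decomposition. In characteristic \(p\) a connection need not have such a decomposition (Example \ref{bessel}), so we use a different invariant. Let \(Z^\circ=T^*U'\), let \(L\) be its function field, and let \(\eta\) be its tautological \(1\)-form.

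\begin{defn}
An \emph{irregular class} at \(P\in D\) is a divisorial valuation \(v:L^\times\twoheadrightarrow\Z\), lying over \(P'\), along which \(d\eta\) has a pole of order exactly one. Its \emph{ramification index} \(e_v\) is the value of \(v\) on a uniformizer of \(X'\) at \(P'\).
\end{defn}

Fix a finite set \(\Sigma\) of irregular classes. We will construct a smooth surface \(Z\), with an affine map \(\pi:Z\to X'\), by adding to \(Z^\circ\) one affine line \(\Delta_v\) for each \(v\in\Sigma\). Put \(\Delta=\bigsqcup_v\Delta_v\), and let \(c:\cZ\to Z\) be the \(p\)-th root stack along \(\Delta\), with tautological line bundle \(\OO(1)\). For a quasicoherent sheaf \(\cF\) on \(\cZ\), put \(\cF_n=c_*(\cF(n))\).

Crystalline differential operators on \(U\) form an Azumaya algebra \(\cD^\circ\) on \(Z^\circ\). Let \(\cD\) be its extension to \(Z\) consisting of the operators whose reduced norm has no pole along \(\Delta\). We will see that \(\cD\) is a coherent sheaf of algebras.

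\begin{defn}\label{moduli}
Let \(T\) be a \(k\)-scheme.
\begin{enumerate}
\item A \(T\)-point of \(\cM_{\dR}(\Sigma)\) is a rank \(r\) vector bundle \(E\) on \(X_T\) with a relative connection \(\nabla\) on \(E|_{U_T}\), such that the operators in \(\pi_*\cD\) carry sections of \(E\) to sections of \(E\).
\item A \(T\)-point of \(\cM_{\Dol}(\Sigma)\) is a quasicoherent sheaf \(\cF\) on \(\cZ_T\) such that every \(\pi_*\cF_n\) is a rank \(r\) vector bundle on \(X'_T\).
\item A \(T\)-point of the \emph{Hitchin base} \(\cA\) is a relative effective Cartier divisor \(C\subset Z_T\) which is finite flat of degree \(r\) over \(X'_T\). We write \(\cC=C\times_Z\cZ\), and we let \(\cP\to\cA\) be the relative Picard stack of \(\cC\).
\end{enumerate}
\end{defn}

The bundles \(\pi_*\cF_n\) are a chain of extensions to \(X'\) of a single Higgs bundle on \(U'\). Thus \(\cM_{\Dol}(\Sigma)\) is a stack of parabolic meromorphic Higgs bundles.

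\begin{remark}\label{introremark}
Suppose no \(e_v\) is divisible by \(p\). Then these definitions give the familiar objects (Proposition \ref{tame}). An irregular class is a Puiseux polar part \(q\), up to conjugation, and \(\cM_{\dR}(\Sigma)\) classifies connections which are formally sums of direct images of connections
\[q\,\frac{dx}{x}+(\text{logarithmic connection}).\]
The residues are unrestricted. When \(p>r\), no other classes contribute. Taking only \(q=0\) at each point of \(D\) gives exactly the stacks in \cite{barz}.
\end{remark}

\subsection{Irregular non-abelian Hodge theory}

Both stacks have Hitchin morphisms to \(\cA\). On the de Rham side, this morphism is given by the characteristic polynomial of the \(p\)-curvature.

\begin{theorem}\label{main}
For all \(p\), \(r\) and \(\Sigma\), there is an \'etale \(\cP\)-torsor \(\cS\) over \(\cA\) and an equivalence of \(\cA\)-stacks
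\[\cS\times^{\cP}\cM_{\Dol}(\Sigma)\simeq\cM_{\dR}(\Sigma).\]
In particular, the two moduli stacks are isomorphic \'etale locally on \(\cA\).
\end{theorem}

Every rank \(r\) connection on \(U\) extends to a point of \(\cM_{\dR}(\Sigma)\) for some \(\Sigma\), and likewise for Higgs bundles on \(U'\) (Proposition \ref{exhaust}). So the theorem covers all singularities.

The correspondence can be made to respect stability. A connection is \emph{semistable} if no \(\nabla\)-invariant subbundle has larger slope. A coherent sheaf \(\cF\) on \(\cZ\) with support finite over \(X'\) has a rank, that of \(\pi_*\cF_0\), and a parabolic degree
\[\deg\cF=\frac1p\sum_{n=0}^{p-1}\deg\pi_*\cF_n.\]
These define semistability on the Dolbeault side. Let \(\cP^\circ\subset\cP\) consist of the line bundles of degree zero on every irreducible component of every geometric fiber.

\begin{theorem}\label{mainss}
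There is an open substack \(\cS^\circ\subset\cS\), which is an \'etale \(\cP^\circ\)-torsor over all of \(\cA\), such that for every \(d\in\Z\) the equivalence of Theorem \ref{main} induces
\[\cS^\circ\times^{\cP^\circ}\cM^{\mathrm{ss}}_{\Dol}(\Sigma)_{\deg=d/p}\simeq\cM^{\mathrm{ss}}_{\dR}(\Sigma)_{\deg=d}.\]
\end{theorem}

Corollary \ref{weights} extends this to arbitrary real parabolic weights.

\subsection{Poles of bounded order}

The most literal extension of Barz's theorem would replace \(D\) by an effective divisor \(\fd=\sum m_PP\) with support \(D\). It would concern the stack \(\cM_{\dR}(\fd)\) of \emph{all} rank \(r\) connections \(E\to E\otimes\Omega^1_X(\fd)\), with its Hitchin morphism \cite{hz}
\[h:\cM_{\dR}(\fd)\to\cA(\fd)=\bigoplus_{i=1}^rH^0(X',\Omega^1_{X'}(\fd')^{\otimes i}).\]
Call an \(\cA(\fd)\)-stack a \emph{Dolbeault candidate} if it contains the stack of rank \(r\) Higgs bundles on \(X'\) with values in \(\Omega^1_{X'}(\fd')\) as an open and closed substack. Such Higgs bundles on any root stack over \(X'\) form a Dolbeault candidate.

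\begin{theorem}\label{nogo}
Suppose \(m_P\geq2\) for some \(P\), and let \(\cM\) be a Dolbeault candidate.
\begin{enumerate}
\item The stacks \(\cM\) and \(\cM_{\dR}(\fd)\) are not isomorphic over any nonempty \'etale \(\cA(\fd)\)-scheme.
\item Let \(C\in\cA(\fd)(k)\) be an integral spectral curve whose only singularity is one node over \(P'\), and whose normalization is \'etale over \(X'\) at all points above \(D'\). Then the fibers of \(\cM\) and \(\cM_{\dR}(\fd)\) over \(C\) are not even homeomorphic.
\end{enumerate}
\end{theorem}

Curves as in (2) exist already for \(X=\mathbb{P}^1\) and \(r=2\) (Example \ref{nodal}). So in general neither a flat cover of the base nor passage to reduced stacks repairs the literal statement.

\subsection{Earlier work}

\subsubsection{Relation to work of Barz and Shen}
For \(D=\emptyset\), Theorems \ref{main} and \ref{mainss} are due to Groechenig \cite{groechenig}, Chen--Zhu \cite{cz} and de Cataldo--Groechenig--Zhang \cite{dCGZ}. Logarithmic versions were obtained by Shen \cite{shen18}, Li--Sun \cite{lisun}, de Cataldo--Zhang \cite{dCZ} and Barz \cite{barz}. Most recently, Shen \cite{shen26} matched the semistable logarithmic objects for arbitrary prescribed residues and weights. All of these papers allow at most simple poles. Several of them treat reductive groups, whereas we only treat vector bundles.

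Our passage from an Azumaya algebra to moduli stacks follows Groechenig and Barz. The new input is an Azumaya property for every irregular class (Theorem \ref{azumaya}); in the logarithmic case, Barz draws on Hablicsek \cite{hablicsek} for this step. The substack \(\cS^\circ\) is modelled on the very good splittings of \cite{dCGZ}. The device of choosing residues \(\mathbb{F}_p\)-linearly appears in \cite{lisun} and \cite{shen26}.

\subsubsection{Relation to work of Rains}
Rains \cite{rains} interprets differential equations with prescribed singularities as sheaves on blowups of noncommutative ruled surfaces, and he proves that in characteristic \(p\) these surfaces are maximal orders. This is the closest precedent for our \(\cD\), although we do not use his results. We need the precise structure of \(\cD\) along \(\Delta\). We find it by following a differential form which represents the Brauer class through the blowups, a technique borrowed from Kato's ramification theory \cite{kato}.

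\subsubsection{Relation to the complex theory}
Our theorems are analogues of the wild correspondence of Biquard--Boalch \cite{bb}. The description of irregular Higgs bundles by sheaves on a blown-up ruled surface goes back to Kontsevich--Soibelman \cite{ks}, Szab\'o \cite{szabo} and Diaconescu--Donagi--Pantev \cite{ddp}.

\subsection{Organization of this paper}

Section \ref{surfacesec} constructs \(Z\) and finds a normal form for \(\eta\). Section \ref{azumayasec} deduces the Azumaya property. Section \ref{hitchinsec} makes the moduli stacks explicit and defines their Hitchin morphisms. The three theorems above are proved in Sections \ref{nahsec}, \ref{sssec} and \ref{nogosec}. Our moduli functors commute with filtered colimits of rings, so we take all test schemes to be locally noetherian.

\section{The surface attached to a set of irregular classes}\label{surfacesec}

\begin{notn}
We view \(\OO_{X'}\) as a subsheaf of \(F_*\OO_X\). At \(P\in D\) we choose a uniformizer \(x\), so that \(t=x^p\) is a uniformizer at \(P'\). We write \(\theta=x\partial_x\) and \(\eta=\xi\dlog t\), so \(L=k(X')(\xi)\).
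\end{notn}

\subsection{A normal form for the tautological form}

\begin{prop}\label{surface}
There is a unique smooth surface \(Z=Z_\Sigma\), affine over \(X'\) and equal to \(Z^\circ\) over \(U'\), whose fibers over \(D'\) are set-theoretically the disjoint union of curves \(\Delta_v\simeq\A^1\) with valuations \(v\in\Sigma\).

On a Zariski neighborhood of \(\Delta_v\) there is a finite decomposition
\begin{equation}\label{normalform}
\eta=\eta_v+\sum_i b_i\,u_i^{-n_i}\dlog u_i,\qquad b_i\in k,\quad n_i>0.
\end{equation}
Here the \(u_i\) are regular functions with zero set \(\Delta_v\), the form \(\eta_v\) is a section of \(\Omega^1_Z(\log\Delta)\), and the residue \(\rho\) of \(\eta_v\) is an isomorphism \(\Delta_v\to\A^1\).
\end{prop}

\begin{proof}
Uniqueness holds because \(\pi_*\OO_Z\) must consist of the functions on \(Z^\circ\) with no pole along \(\Sigma\).

\emph{Step 1: levels.} Let \(\bar Z_0\) be the projective completion of \(\Tot(\Omega^1_{X'}(2D'))\). A \emph{model} is a surface obtained from \(\bar Z_0\) by successively blowing up closed points over \(D'\). The complement \(B\) of \(Z^\circ\) in a model is a strict normal crossings divisor whose dual graph is a tree. The \emph{level} of a component of \(B\) is the pole order of \(d\eta\) along it, minus one. Let \(R\) be the divisor on \(B\) whose multiplicities are the levels.

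On \(\bar Z_0\) near \(P'\), use the fiber coordinates \(z=t\xi\) and \(w=1/z\). Then
\[\eta=t^{-1}z\dlog t=t^{-1}w^{-1}\dlog t.\]
So all levels are \(1\), and \(\eta\) is a section of \(\Omega^1(\log B)(R)\). By the formula for the canonical divisor of a blowup, the exceptional curve has level \(n+n'\) if we blow up the intersection of components of levels \(n,n'\). It has level \(n-1\) if we blow up a smooth point of \(B\) on a component of level \(n\).

Call a blowup \emph{admissible} if its center lies on some component of positive level. Under admissible blowups, all levels stay nonnegative. A component of level zero is created exactly when we blow up a smooth point of \(B\) of level \(1\). From then on it meets the rest of \(B\) in a single point, lying on a component of positive level. The complement of that point is an affine line which later admissible blowups do not touch.

\emph{Step 2: the surface.} Repeatedly blow up centers of valuations in \(\Sigma\) which are closed points. By Zariski's lemma on divisorial valuations, after finitely many steps we reach a model \(\bar Z\) on which every \(v\in\Sigma\) is a curve. All of these blowups are admissible. Otherwise, the first inadmissible center would be a smooth point of \(B\) of level zero. Every divisor over such a point has negative level, whereas \(v\) has level zero.

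Let \(Q\) be the union of the components of \(B\) not in \(\Sigma\), and put \(Z=\bar Z\setminus Q\). Its fibers over \(D'\) are as claimed. The dual graph of \(Q\) is still a tree, since we only removed leaves, and it contains the section at infinity. Give each component of \(Q\) the coefficient \(N^{-j}\), where \(j\) is its distance from that section. For \(N\gg0\), the resulting \(\mathbb{Q}\)-divisor has positive degree on every component of every fiber of \(\bar Z\to X'\). It is therefore relatively ample. As its support is \(Q\), the map \(Z\to X'\) is affine.

\emph{Step 3: the decomposition.} We claim that at each closed point \(y\) over \(D'\) of each model in Step 2,
\[\eta=\eta_y+\sum_i b_iu_i^{-n_i}\dlog u_i,\qquad \eta_y\in\Omega^1(\log B)(R)_y,\]
where \(b_i\in k\), \(n_i>0\), and the \(u_i\) are regular with zero set \(B\) near \(y\). On \(\bar Z_0\) the sum can be taken empty. Under the blowup of a node of \(B\), logarithmic forms pull back to logarithmic forms and \(R\) pulls back to the new \(R\). So the same decomposition still works.

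Now blow up a smooth point \(y\) of \(B\), of level \(n\geq1\), with exceptional curve \(Y\). Choose parameters \(u,z\) at \(y\) with \(B=\{u=0\}\), and write
\[\eta_y=u^{-n}(f\dlog u+f^*dz),\qquad f,f^*\in\OO_y.\]
Move the term \(f(y)u^{-n}\dlog u\) into the sum. What remains is
\begin{equation}\label{remainder}
u^{-n}\bigl((f-f(y))\dlog u+f^*dz\bigr).
\end{equation}
After pullback, both \((f-f(y))\dlog u\) and \(dz\) are sections of \(\Omega^1(\log B)(-Y)\). The new \(R\) is the pullback of the old one minus \(Y\). So \eqref{remainder} is a section of the new \(\Omega^1(\log B)(R)\) along all of \(Y\), which proves the claim.

Apply this to the blowup creating \(v\), for which \(n=1\), and let \(\eta_v\) be the form \eqref{remainder}. This gives \eqref{normalform}. The function \(z_1=z/u\) is a coordinate on \(\Delta_v\). If \(f-f(y)\equiv f_1u+f_2z\) modulo \(\mathfrak m_y^2\), then
\[\rho=f_1+(f_2+f^*(y))z_1.\]
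The terms of the sum in \eqref{normalform} are closed, so \(d\eta_v=d\eta\). This form has a pole along \(\Delta_v\), and its residue is \(\pm d\rho\). Hence \(\rho\) has degree exactly one.
\end{proof}

For \(\Sigma_1\subset\Sigma\), the construction exhibits \(Z_{\Sigma_1}\) as an open subset of \(Z_\Sigma\): the ampleness argument applies equally to the complement of the lines in \(\Sigma\setminus\Sigma_1\).

\subsection{The class of an arc}

An \emph{arc} at \(P\) is a point of \(Z^\circ\) with values in a finite extension \(K\) of \(k((t))\), compatible with the map to \(X'\).

\begin{lemma}\label{arcs}
For each arc at \(P\) there is exactly one irregular class \(v\) such that the arc extends to a map \(\Spec\OO_K\to Z_{\{v\}}\).
\end{lemma}

\begin{proof}
Uniqueness follows from the separatedness of \(Z_{\{v_1,v_2\}}\). For existence, start with \(\bar Z_0\), and blow up the center of the arc for as long as this is admissible. Suppose this never stops. By embedded resolution, the formal curve traced by the arc eventually becomes smooth and transverse to \(B\) at a smooth point of \(B\). Each further blowup then lowers the level at the center by one, a contradiction. So the center ends up on the affine line in a component \(v\) of level zero. Functions on \(Z_{\{v\}}\) are regular along this line, so the arc extends to \(Z_{\{v\}}\).
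\end{proof}

\section{The irregular Azumaya property}\label{azumayasec}

\subsection{Recollections on cyclic algebras}

For a field \(K\) of characteristic \(p\), and \(a\in K\), \(b\in K^\times\), let \([a,b)\) be the central simple algebra with generators \(\alpha,\beta\) and relations
\[\alpha^p-\alpha=a,\qquad\beta^p=b,\qquad\alpha\beta=\beta(\alpha+1).\]
There is an additive map \(\delta:\Omega^1_K\to\Br(K)\) sending \(a\dlog b\) to the class of \([a,b)\) \cite[\S9.2]{gs}.

By \cite{bmr}, \(F_*\cD_U\) is the direct image of an Azumaya algebra \(\cD^\circ\) of degree \(p\) on \(Z^\circ\), with \(\xi\) acting as \(\theta^p-\theta\). Since \(\theta x=x(\theta+1)\), its generic fiber is \(A=[\xi,t)\). This algebra has class \(\delta(\eta)\).

\subsection{The order \(\cD\)}

\begin{lemma}\label{brauer}
Let \(v\in\Sigma\).
\begin{enumerate}
\item Every closed point \(y\in\Delta_v\) has a connected \'etale neighborhood \(V\to Z\) such that \(A\otimes_Lk(V)\) is a matrix algebra.
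\item The completion \(\hat A_v\) is a division algebra of the form \([a,u)\), with \(v(a)=0\) and \(v(u)=1\). The function \(v\circ\Nrd\) is a discrete valuation on it, for which \(\alpha\) is integral and \(\beta\) is a uniformizer.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra \([b_iu_i^{-n_i},u_i)\) is defined over \(k(u_i)\), so it is split by Tsen's theorem. Hence \eqref{normalform} gives \([A]=\delta(\eta_v)\). Choose parameters \(u,z\) at \(y\) with \(\Delta_v=\{u=0\}\), and write \(\eta_v=a\dlog u+b\dlog(1+z)\) with \(a,b\in\OO_{Z,y}\). Then
\[[A]=[a,u)+[b,1+z)\quad\text{in }\Br(L).\]
Adjoining Artin--Schreier roots of \(a\) and \(b\) is \'etale at \(y\) and splits both terms. This proves (1).

The second term is unramified at \(v\). Over the completion \(\hat L_v\) it therefore comes from \(\Br(k(\Delta_v))=0\). So \(\hat A_v\simeq[a,u)\). The restriction of \(a\) to \(\Delta_v\) is the coordinate \(\rho\), so \(\alpha\) generates an unramified field extension of degree \(p\). The uniformizer \(u\) is not a norm from it, and so \([a,u)\) is a division algebra. On a central division algebra over a complete discretely valued field, \(v\circ\Nrd\) is a valuation. Finally, \(\Nrd\alpha=a\) and \(\Nrd\beta=u\).
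\end{proof}

\begin{construction}
Let \(j:Z^\circ\to Z\) be the inclusion. For \(n\in\Z\), let \(\cJ^n\subset j_*\cD^\circ\) be the subsheaf defined by the conditions \(v\circ\Nrd\geq n\) at the generic points of the \(\Delta_v\). By Lemma \ref{brauer}(2), each condition defines a lattice. So \(\cJ^n\) is coherent and reflexive, hence locally free. We have
\[\cD=\cJ^0,\qquad \cJ^m\cJ^n\subset\cJ^{m+n},\qquad\cJ^{n+p}=\cJ^n(-\Delta).\]
In particular \(\cD\) is a sheaf of algebras. A function \(f\) on \(X\) has reduced norm \(f^p\), so \(F_*\OO_X\subset\pi_*\cD\).
\end{construction}

\subsection{Passing to the root stack}

Where \(\Delta=\{u=0\}\), the stack \(\cZ\) is the quotient of \(\{s^p=u\}\) by \(\mu_p\). A quasicoherent sheaf \(\cF\) is then a \(\Z/p\)-graded \(\OO_Z[s]/(s^p-u)\)-module, with graded pieces \(\cF_0,\dots,\cF_{p-1}\). Globally, \(\cF\) is the same as the chain
\[\cdots\to\cF_n\to\cF_{n+1}\to\cdots,\qquad\cF_{n+p}=\cF_n(\Delta).\]
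The functor \(c_*\) is exact and commutes with base change, and \(c_*\OO(n)=\OO(\lfloor n/p\rfloor\Delta)\). For a scheme \(Y\) over \(Z\), every line bundle on \(Y\times_Z\cZ\) is, Zariski locally on \(Y\), some \(\OO(n)\): take a homogeneous generator. Put
\[\cV=\OO\oplus\OO(1)\oplus\cdots\oplus\OO(p-1).\]

\begin{theorem}[Irregular Azumaya property]\label{azumaya}
The algebra \(\cD^\circ\) extends to an Azumaya algebra \(\tD\) on \(\cZ\) with \(\tD_n=\cJ^{-n}\) for all \(n\). \'Etale locally on \(Z\), it is isomorphic to \(\underline{\End}(\cV)\).
\end{theorem}

\begin{proof}
The chain \((\cJ^{-n})\) defines a subsheaf \(\tD\) of the direct image of \(\cD^\circ\) on \(\cZ\). It suffices to identify it with \(\underline{\End}(\cV)\) on an \'etale neighborhood of each closed point of \(\Delta\), by a map which is multiplicative away from \(\Delta\).

Take \(V\) as in Lemma \ref{brauer}(1), affine and small enough that \(\Delta_V=\{u=0\}\) is irreducible. Identify \(A\otimes k(V)\) with \(\End(k(V)^p)\). Let \(W_n\subset k(V)^p\) be the reflexive hull of \(\cJ^{-n}\cdot\OO_V^p\). These form an increasing chain of vector bundles, with \(W_{n+p}=u^{-1}W_n\) and \(\cJ^{-m}W_n\subset W_{m+n}\).

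After completing at the generic point of \(\Delta_V\), we have \(W_n=\beta^{-n}W_0\), and \(\det\beta\) is a uniformizer. So \(W_n/W_{n-1}\) has generic rank one on \(\Delta_V\). It is killed by \(u\), and it has projective dimension at most one over \(\OO_V\), so it has no torsion over \(\OO_{\Delta_V}\). It is therefore a line bundle on \(\Delta_V\).

Shrink \(V\), and for \(0\leq i<p\) choose \(w_i\in W_{-i}\) generating \(W_{-i}/W_{-i-1}\). By Nakayama's lemma, after shrinking again,
\[W_n=\bigoplus_{i=0}^{p-1}\OO_V\bigl(\lfloor (n+i)/p\rfloor\Delta_V\bigr)w_i=\cV_n.\]
Thus \(\cH_n:=\underline{\End}(\cV)_n\) consists of the operators sending \(W_m\) into \(W_{m+n}\) for every \(m\). In particular \(\cJ^{-n}|_V\subset\cH_n\), and we must prove equality.

Both sides are vector bundles. They agree off \(\Delta_V\), because \(\cD^\circ\) is Azumaya. So we may complete at the generic point of \(\Delta_V\). There \(\cJ^{-n}=\beta^{-n}\cD\) and \(\cH_n=\beta^{-n}\cH_0\), so we may take \(n=0\). The ring \(\cH_0/\beta\cH_0\) is the product of the \(p\) fields \(\End(W_{-i}/W_{-i-1})=k(\Delta_V)\). Since \(\alpha\beta=\beta(\alpha+1)\), the element \(\alpha\) has components \(\alpha_0,\alpha_0+1,\dots,\alpha_0+p-1\) in this product. They are distinct, so \(\alpha\) generates it. Hence \(\cH_0=\cD+\beta\cH_0\). Iterating gives \(\cH_0=\cD+u\cH_0\), and Nakayama's lemma finishes the proof.
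\end{proof}

\begin{cor}\label{morita}
For any scheme \(Y\) over \(Z\), the functor \(c_*\) is an equivalence from quasicoherent \(\tD\)-modules on \(Y\times_Z\cZ\) to quasicoherent \(\cD\)-modules on \(Y\). It takes the twist by \(\OO(1)\) to \(\cJ^{-1}\otimes_{\cD}(-)\).
\end{cor}

\begin{proof}
This is \'etale local, so assume that \(Y\) is affine, \(\Delta\) is principal, and \(\tD=\underline{\End}(\cV)\). Then \(\cF\mapsto\cV\otimes\cF\) identifies quasicoherent sheaves with \(\tD\)-modules. By the graded description, \(\cV^\vee\) is a compact projective generator of the category of quasicoherent sheaves. So \(\cF\mapsto\Hom(\cV^\vee,\cF)=\Gamma(c_*(\cV\otimes\cF))\) is an equivalence onto modules over \(\End(\cV)=\Gamma(Y,\cD)\). For the last claim, the natural map between the two functors is an isomorphism on \(\tD\), and both commute with colimits.
\end{proof}

\section{The moduli stacks and their Hitchin morphisms}\label{hitchinsec}

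Since \(\pi\) is affine, a \(T\)-point of \(\cM_{\dR}(\Sigma)\) is the same as a \(\cD\)-module \(M\) on \(Z_T\) such that \(\pi_*M=F_*E\) is locally free of rank \(pr\). Indeed, if \(F_*E\) is locally free, then \(E\) is \(T\)-flat with torsion-free fibers, and so \(E\) is locally free.

\subsection{Tamely ramified classes}

Let \(e\) be prime to \(p\), and put \(x_e=x^{1/e}\), \(t_e=x_e^p\). For \(f=\sum f_nx_e^n\in k((x_e))\), Jacobson's formula gives
\begin{equation}\label{jacobson}
(\theta+f)^p-(\theta+f)=\xi+f^\sharp,\qquad f^\sharp:=f^p-f+\theta^{p-1}(f)=\sum_n(f_n^p-f_{pn})t_e^n.
\end{equation}
Solving for the coefficients from the most negative one upwards, we see that \(q\mapsto q^\sharp\) is a bijection \(x_e^{-1}k[x_e^{-1}]\to t_e^{-1}k[t_e^{-1}]\). It preserves pole orders and commutes with the Galois group \(\mu_e\).

A \emph{Puiseux polar part} is an element \(q\in x_e^{-1}k[x_e^{-1}]\) with trivial stabilizer in \(\mu_e\). For such a \(q\), let \(X_e\) be the Kummer cover of a small neighborhood of \(P\), and put
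\[Z_q=X_e'\times\Spec k[\zeta],\qquad\zeta=\xi-q^\sharp.\]
Its function field is a \(\mu_e\)-extension of \(L\). Let \(v_q\) be the restriction to \(L\) of the valuation of the line \(\{t_e=0\}\).

\begin{prop}\label{tame}
The irregular classes at \(P\) with \(p\nmid e_v\) are exactly the \(v_q\).

Suppose that \(\Sigma\) consists of such classes, and choose one \(q\) for each. Let \(T=\Spec R\). A bundle \(E\) on \(X_T\) with a connection over \(U_T\) is stable under \(\pi_*\cD\) if and only if its completion at each \(P\in D\) has the form
\[\hat E=\bigoplus_qE_q,\qquad\nabla=\bigoplus_q\Bigl(\nabla_q+q\,\frac{dx}{x}\Bigr),\]
where \(E_q\) is a module over \(R[[x_e]]\), with \(e=e_{v_q}\), and \(\nabla_q\) is a logarithmic connection on it.
\end{prop}

\begin{proof}
Every nontrivial conjugate of \(\zeta\) has a pole along \(\{t_e=0\}\), so this line has trivial decomposition group. Hence the extension is \'etale at \(v_q\), with trivial residue extension. As \(d\eta=e\,d\zeta\wedge\dlog t_e\), we see that \(v_q\) is an irregular class of index \(e\).

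Conversely, suppose \(p\nmid e_v\), and take a formal curve transverse to \(\Delta_v\). Its function field is \(k((t_{e_v}))\). The polar part of \(\xi\) on it is \(q^\sharp\) for a Puiseux polar part \(q\), with \(e\) dividing \(e_v\). This arc lifts to \(Z_q\), so it has class \(v_q\). By Lemma \ref{arcs}, \(v=v_q\).

Now let \(v_q\in\Sigma\). Functions on \(Z\) are regular on \(Z_q\), so we have a morphism \(Z_q\to Z\) of smooth surfaces. It is \'etale in codimension one, hence \'etale. It restricts to a birational morphism of affine lines \(\{t_e=0\}\to\Delta_{v_q}\), which must be an isomorphism. So it identifies the formal completions along these lines.

By \eqref{jacobson}, \((\theta-q)^p-(\theta-q)=\zeta\). The algebra generated by \(\OO_{X_e}\) and \(\theta-q\) is thus locally free of rank \(p^2\) on \(Z_q\). Off \(\{t_e=0\}\) it is the pullback of \(\cD^\circ\). At the generic point of that line, it completes to the valuation ring of the division algebra \([e\zeta,t_e)\), with \(\alpha=e(\theta-q)\) and \(\beta=x_e\). So it is the pullback of \(\cD\).

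The \(t\)-adic completion of \(\pi_*\cD\otimes R\) is therefore the product, over \(q\), of the completions of \(R[x_e]\langle\theta-q\rangle\). Stability of \(E\) under \(\pi_*\cD\) can be tested after completion, and the description follows.
\end{proof}

In the same way, \(\cF\) splits formally into sheaves on the \(Z_q\). That is, the Higgs field is a sum of direct images of fields \(q^\sharp\,dt/t+(\text{logarithmic})\). For \(q=0\) we find \(Z=\Tot(\Omega^1_{X'}(D'))\) and \(\pi_*\cD=F_*\cD_X(\log D)\). Finally, a spectral curve \(C\) satisfies \(r=\sum e_v\,(C\cdot\Delta_v)\), summed over the classes at \(P\). So it misses all \(\Delta_v\) with \(e_v>r\). This proves the assertions of Remark \ref{introremark}.

\begin{exmp}\label{bessel}
Consider the rank \(p\) Bessel connection defined by the operator \(\theta^p-x^{-1}=\theta-x^{-1}+\xi\). If \(G\) denotes this operator, then \(G^p-G=\xi^p-t^{-1}\) by \eqref{jacobson}. So the spectral curve is the inseparable cover \(t\xi^p=1\), and the connection remains irreducible over every finite separable extension of \(k((x))\). Put \(u=1/\xi\) and \(z=\xi(t\xi^p-1)\). Then
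\[t=u^p(1+uz),\qquad\eta=\frac{z\dlog u+dz}{1+uz}.\]
Thus \(\{u=0\}\) is an irregular class with \(e_v=p\), and the spectral curve \(\{z=0\}\) meets it transversally.
\end{exmp}

\subsection{Hitchin-type morphisms}

The functor \(\cA\) is represented by an open subscheme of the Hilbert scheme of \(\bar Z\). In particular, it is locally of finite type over \(k\).

\begin{lemma}\label{fitting}
Let \(V\to Z_T\) be \'etale, and let \(G\) be a coherent sheaf on \(V\) which is flat, with quasi-finite support, over \(X'_T\). Then the zeroth Fitting ideal of \(G\) defines a relative effective Cartier divisor \(\Div G\), flat over \(X'_T\). This divisor is the schematic closure of its restriction to \(U'_T\), and \(G\) is a sheaf on it.
\end{lemma}

\begin{proof}
The sheaf \(G\) is \(T\)-flat, and its fibers are pure of dimension one on smooth surfaces. So it is locally the cokernel of a square matrix, whose determinant is a nonzerodivisor on each fiber. Thus \(\Div G\) is a relative Cartier divisor. Its fibers have no embedded points and no vertical components, so it is flat over \(X'_T\) by the fiberwise criterion. Hence \(t\) is a nonzerodivisor on it, which gives the claim about closures. The Fitting ideal always annihilates \(G\).
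\end{proof}

For \(V=Z_T\) and \(G\) finite over \(X'_T\), the divisor \(\Div G\) is cut out over \(U'_T\) by the characteristic polynomial of the Higgs field on \(\pi_*G\).

\begin{construction}\label{hitchin}
For \(\cF\in\cM_{\Dol}(\Sigma)(T)\), the divisors \(\Div\cF_n\) agree over \(U'_T\), so they are equal. Their common value \(C\) is the Hitchin image of \(\cF\). By Lemma \ref{fitting}, \(\cF\) is a sheaf on \(\cC\).

Let \(M\in\cM_{\dR}(\Sigma)(T)\). On an \'etale chart where \(\tD=\underline{\End}(\cV)\), Corollary \ref{morita} gives
\[M=c_*(\cV\otimes\cG)=\cG_0\oplus\cdots\oplus\cG_{p-1}\]
for a sheaf \(\cG\) on the root stack. Lemma \ref{fitting} applies to the summands, and again the divisors \(\Div\cG_n\) are equal. Over \(U'_T\), a change of splitting twists \(\cG\) by a line bundle, which does not affect its Fitting ideal. So these divisors glue to a divisor \(C\subset Z_T\), and \(M\) is a sheaf on \(C\). As \(\Div M=pC\), the divisor \(C\) is finite flat of degree \(r\). It is the Hitchin image of \(M\).
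\end{construction}

\begin{remark}\label{pcurv}
Over \(U'_T\), this \(C\) is the spectral curve of the \(p\)-curvature. To see this, let \(x\) be an invertible \'etale coordinate. On the \'etale cover \(\alpha^p-\alpha=\xi\), the algebra \(\cD^\circ\) is split by \(\OO[x]/(x^p-t)\), with \(\theta\) acting as \(x\partial_x+\alpha\). So locally \(M\simeq\cG\otimes_{\OO_{X'}}\OO_X\), compatibly with \(x\) and \(\xi\). Taking Fitting ideals on \(Z^\circ\times_{X'}X\) gives the claim.
\end{remark}

\begin{prop}\label{exhaust}
Every rank \(r\) connection on \(U\) extends to a \(k\)-point of \(\cM_{\dR}(\Sigma)\) for some \(\Sigma\). Every rank \(r\) Higgs bundle on \(U'\) extends to a \(k\)-point of \(\cM_{\Dol}(\Sigma)\) for some \(\Sigma\).
\end{prop}

\begin{proof}
Let \(\Sigma\) consist of the classes, in the sense of Lemma \ref{arcs}, of the branches of the spectral curve over \(D'\). Functions on \(Z\) are regular on all these branches, so the schematic closure \(C\subset Z\) of the spectral curve is finite over \(X'\). Then \(\pi_*\cD\) acts on the connection through the coherent algebra \(\pi_*(\cD|_C)\). If \(E_0\) is any extension of the bundle to \(X\), then \(\pi_*\cD\cdot E_0\) is a coherent, torsion-free, stable extension. For a Higgs bundle, use \(\OO_C\) in the same way and pull back along \(c\).
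\end{proof}

\section{Irregular non-abelian Hodge theory}\label{nahsec}

\subsection{The stack of splittings}

\begin{defn}
For \(C\in\cA(T)\), a \emph{splitting} is a \(\tD\)-module \(\cW\) on \(\cC\) which is locally free of rank \(p\) over \(\OO_{\cC}\). Splittings form a stack \(\cS\) over \(\cA\).
\end{defn}

If \(\cW\) is a splitting, Morita theory shows that \(\cL\mapsto\cW\otimes\cL\) is an equivalence \(\cP(T)\to\cS(T)\). In particular, on the charts of Theorem \ref{azumaya}, every splitting is Zariski locally isomorphic to some \(\cV(n)\).

\begin{prop}\label{torsor}
Let \(C\in\cA(k)\). For each \(y\in C\cap\Delta\), choose a splitting \(\cW_y\) of \(\tD\) over the henselization of \(Z\) at \(y\).
\begin{enumerate}
\item There is a splitting on \(\cC\) which is isomorphic at each \(y\) to the restriction of \(\cW_y\).
\item Every splitting on \(\cC\) extends over an \'etale neighborhood of \(C\) in \(\cA\).
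\end{enumerate}
Consequently \(\cS\) is an \'etale \(\cP\)-torsor.
\end{prop}

\begin{proof}
On the \'etale site of \(C\), consider the stack of splittings which are isomorphic to \(\cW_y\) at all points over \(y\), for each \(y\). It is locally nonempty, any two objects are locally isomorphic, and the automorphism sheaf of an object is \(\OO_C^\times\). So it is a \(\mathbb{G}_m\)-gerbe. Now \(H^2_{\text{\'et}}(C,\mathbb{G}_m)=0\) for any scheme of finite type and dimension one over \(k\) \cite[\S1]{brauer}. This proves (1).

For (2), let \(R\) be the complete local ring of \(\cA\) at \(C\). Given a splitting over \(R/\mathfrak m^n\), its lifts to \(R/\mathfrak m^{n+1}\) exist \'etale locally on \(C\), since it is locally a twist of \(\cV\). Any two lifts differ by a line bundle which is trivial modulo \(\mathfrak m^n\), so they are locally isomorphic. The lifts thus form a gerbe banded by the coherent sheaf \(\OO_C\otimes\mathfrak m^n/\mathfrak m^{n+1}\), whose \(H^2\) vanishes. We obtain a compatible system of splittings.

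Apply \(c_*\), Grothendieck's existence theorem on the proper scheme \(C_R\), and Corollary \ref{morita}. This produces a coherent \(\tD\)-module on \(\cC_R\) inducing the system. It is locally free of rank \(p\) along the closed fiber, hence everywhere by properness. The functor of isomorphism classes of splittings is locally of finite presentation. So Artin approximation \cite{artin} gives a splitting over an \'etale neighborhood with the same closed fiber.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

Let \(C\in\cA(T)\), and let \(\cW\) be a splitting. By Morita theory and Corollary \ref{morita}, the functor
\[\Phi_{\cW}(\cF)=c_*(\cW\otimes\cF)\]
is an equivalence from quasicoherent sheaves on \(\cC\) to quasicoherent \(\cD\)-modules on \(C\). On a chart where \(\cW\simeq\cV(n)\), we have
\begin{equation}\label{localphi}
\Phi_{\cW}(\cF)\simeq\cF_n\oplus\cdots\oplus\cF_{n+p-1}.
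\end{equation}
So \(\Phi_{\cW}(\cF)\) is coherent and flat over \(X'_T\) if and only if all \(\cF_i\) are. In that case, the sheaf \(\cG\) of Construction \ref{hitchin} is \(\cF(n)\). Hence \(\cF\) and \(\Phi_{\cW}(\cF)\) have the same spectral curve, and in particular the same rank.

On either side, an object with Hitchin image \(C\) is scheme-theoretically supported on \(C\). Therefore \(\Phi_{\cW}\) restricts to an equivalence
\begin{equation}\label{fiberequiv}
\cM_{\Dol}(\Sigma)\times_{\cA}T\simeq\cM_{\dR}(\Sigma)\times_{\cA}T,
\end{equation}
since it commutes with base change in \(T\).

The associativity of the tensor product gives coherent isomorphisms
\[\Phi_{\cW\otimes\cL}(\cF)\simeq\Phi_{\cW}(\cL\otimes\cF).\]
Thus \((\cW,\cF)\mapsto\Phi_{\cW}(\cF)\) defines a morphism
\[\cS\times^{\cP}\cM_{\Dol}(\Sigma)\to\cM_{\dR}(\Sigma).\]
By Proposition \ref{torsor}, \'etale locally on \(\cA\) this morphism is \eqref{fiberequiv}. So it is an equivalence. \qed

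\section{Residues and semistability}\label{sssec}

\subsection{Very good splittings}

For a splitting \(\cW\), the sheaf \(W=c_*\cW\) is a vector bundle of rank \(p\) on \(C\). Put
\[N(\cW)=(\det W)^{\otimes2}\otimes\pi^*(\Omega^1_{X'})^{\otimes(1-p)}.\]

\begin{defn}
A splitting \(\cW\) is \emph{very good} if \(N(\cW)\) has degree zero on every irreducible component of every geometric fiber. Let \(\cS^\circ\) be the stack of very good splittings.
\end{defn}

Numerical triviality is an open condition in proper families \cite[XIII, \S4]{sga6}, so \(\cS^\circ\) is open in \(\cS\). The map \(c^*W\to\cW\) is locally diagonal with entries \(1,s,\dots,s^{p-1}\). Hence \(c^*\det W\simeq(\det\cW)(-\binom p2)\), and
\[c^*N(\cW\otimes\cL)\simeq c^*N(\cW)\otimes\cL^{\otimes2p}.\]
So \(\cS^\circ\) is a pseudo-torsor under \(\cP^\circ\).

Over a geometric point of \(\cS\), let \(\cF\) be any coherent sheaf on \(\cC\). Let \(E\) be the coherent sheaf on \(X\) underlying \(\Phi_{\cW}(\cF)\), and put
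\[\epsilon(\cF)=\deg E-p\deg\cF.\]

\begin{lemma}\label{degree}
For a reduced irreducible component \(Y\) of \(C\), with \(\cY=Y\times_Z\cZ\), we have \(2\epsilon(\OO_{\cY})=\deg N(\cW)|_Y\). If \(\cW\) is very good, then \(\epsilon=0\), and \(\Phi_{\cW}\) matches the semistable objects.
\end{lemma}

\begin{proof}
Let \(r_Y\) be the degree of \(Y\) over \(X'\). We have \(\Phi_{\cW}(\OO_{\cY})=W|_Y\), and \((\OO_{\cY})_n=\OO_Y\) for \(0\leq n<p\). By Riemann--Roch,
\begin{align*}
\epsilon(\OO_{\cY})&=\bigl(\chi(W|_Y)-r_Y(1-g)\bigr)-p\bigl(\chi(\OO_Y)-r_Y(1-g)\bigr)\\
&=\deg W|_Y+(p-1)(1-g)r_Y.
\end{align*}
This is the first claim. The function \(\epsilon\) is additive in exact sequences, and by \eqref{localphi} it vanishes on sheaves with finite support. Such sheaves and the \(\OO_{\cY}\) generate the Grothendieck group of coherent sheaves on \(\cC\). So \(\epsilon=0\) when \(\cW\) is very good.

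In that case \(\Phi_{\cW}\) gives a bijection on subobjects which multiplies slopes by \(p\). The saturation of a \(\cD\)-submodule of \(E\) is a \(\nabla\)-invariant subbundle. Conversely, an invariant subbundle is the intersection of \(E\) with a subconnection over \(U\), so it is a \(\cD\)-submodule. The claim about semistability follows.
\end{proof}

\subsection{A residue formula}

To construct very good splittings we need a Fuchs relation which is valid for every irregular class. For a lattice in a connection over \(k((x))\), choose a generator \(w\) of its top exterior power, and call \(\Res(\nabla w/w)\in k\) its \emph{determinant residue}. This does not depend on \(w\), and it is additive in exact sequences.

Let \(y\in\Delta_v\) be a closed point, and write \(\hat\OO_{Z,y}=k[[u,z]]\) with \(\Delta_v=\{u=0\}\). For \(f\in k[[u,z]]\) not divisible by \(u\), let \(m(f)\) be the length of \(k[[u,z]]/(u,f)\).

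\begin{lemma}\label{residue}
\leavevmode
\begin{enumerate}
\item The residues of \(\eta\) on the normalized branches of \(\{f=0\}\), counted with multiplicity, have sum \(m(f)\rho(y)\).
\item Let \(\tau^p-\tau=\rho(y)\). There is a splitting \(\cW_y\) over the henselization at \(y\) with the following property. If \(W\) is the completion of \(c_*\cW_y\), then for every such \(f\) the lattice \(W/fW\) has determinant residue \(m(f)\tau\).
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite extension \(K/k((w))\) and \(a\in K\), we have the trace formula
\[\Res_K(a\,dw)=\Res(\Tr(a)\,dw).\]
In the inseparable case, both sides vanish. Taking \(w=u_i\) shows that \(u_i^{-n_i}\dlog u_i\) has residue zero on each branch \(\gamma\). The form \(\eta_v\) has residue \(\ord_\gamma(u)\rho(y)\). So (1) follows from \eqref{normalform}.

For (2), start with any \(\cW_y\), and let \(\mu(f)\) be the determinant residue of \(W/fW\). Put \(K_f=k[[u,z]][1/t]/(f)\). As in Remark \ref{pcurv}, \((W/fW)[1/t]\) is free of rank one over \(K_f\otimes_{k((t))}k((x))\). So the \(p\)-curvature of its determinant is \(\Tr_{K_f/k((t))}(\xi)\dlog t\). Taking constant terms in \eqref{jacobson}, and using the trace formula and (1), we get
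\begin{equation}\label{asresidue}
\mu(f)^p-\mu(f)=m(f)\rho(y).
\end{equation}

By Weierstrass preparation, we may assume that \(f\) is a distinguished polynomial in \(z\) of degree \(m=m(f)\). Put \(f_\lambda=\lambda f+(1-\lambda)z^m\). The ring \(k[\lambda][[u]][z]/(f_\lambda)\) is finite free over \(k[\lambda][[u]]\). Since \(t\) is a unit times \(u^{e_v}\), it is also finite free over \(k[\lambda][[t]]\). Its tensor product with \(W\) is therefore a vector bundle over \(k[\lambda][[x]]\) with a meromorphic connection. Hence \(\mu(f_\lambda)\) is a polynomial in \(\lambda\). By \eqref{asresidue} it takes finitely many values, so it is constant. Thus
\[\mu(f)=\mu(z^m)=m\,\mu(z).\]

By \eqref{asresidue} again, \(\mu(z)\in\tau+\mathbb{F}_p\). Replacing \(\cW_y\) by \(\cW_y(-1)\) replaces \(W/zW\) by a sublattice of colength one, and so adds \(1\) to \(\mu(z)\). A suitable twist therefore has \(\mu(z)=\tau\).
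\end{proof}

\subsection{The proof of Theorem \ref{mainss}}

By Lemma \ref{degree}, Proposition \ref{torsor}(2) and the openness of \(\cS^\circ\), it remains to find one very good splitting for each \(C\in\cA(k)\).

Choose an \(\mathbb{F}_p\)-linear section \(\sigma:k\to k\) of the surjection \(\tau\mapsto\tau^p-\tau\). For each \(y\in C\cap\Delta\), take \(\cW_y\) as in Lemma \ref{residue}(2) with \(\tau=\sigma(\rho(y))\). Let \(\cW\) be a splitting with these local types, given by Proposition \ref{torsor}(1).

Let \(Y\) be a reduced irreducible component of \(C\), and let \(E_Y\) be the connection underlying \(W|_Y\). Write \(m_y\) for the intersection multiplicity of \(Y\) and \(\Delta\) at \(y\). The residue theorem on \(X\), applied to \(\det E_Y\), gives the following equality in \(k\):
\[\deg E_Y=-\sum_ym_y\,\sigma(\rho(y))=-\sigma\Bigl(\sum_ym_y\,\rho(y)\Bigr).\]
By Lemma \ref{residue}(1), the last sum is the sum of all residues of \(\eta\) on the normalization of \(Y\). So it vanishes. Hence \(p\) divides \(\deg E_Y\), and therefore also
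\[\epsilon(\OO_{\cY})=\deg E_Y-p\deg\pi_*\OO_Y.\]

Line bundles on \(C_{\mathrm{red}}\) have arbitrary multidegrees, and they lift to \(C\) because \(\dim C=1\). Choose \(\cL\) on \(C\) with \(\deg\cL|_Y=-\epsilon(\OO_{\cY})/p\) for every \(Y\). By Lemma \ref{degree}, the splitting \(\cW\otimes c^*\cL\) is very good. \qed

\subsection{Parabolic weights}

Let \(\Gamma\subset\mathbb{R}\) be a nonempty finite union of cosets of \(\Z\). All filtrations below are increasing and right continuous.

A \emph{filtered connection} is a family \((E_b)_{b\in\mathbb{R}}\) of objects of \(\cM_{\dR}(\Sigma)\), all equal over \(U\), with jumps in \(\Gamma\) and with \(E_{b+1}=\cJ^{-1}E_b\). A \emph{filtered Higgs bundle} is a family \((G_a)_{a\in\mathbb{R}}\) of sheaves on \(Z\), all equal over \(U'\), with jumps in \(p^{-1}\Gamma\) and with \(G_{a+1}=G_a(\Delta)\), such that each \(\pi_*G_a\) is locally free of rank \(r\). Their degrees are \(\int_0^1\deg E_b\,db\) and \(\int_0^1\deg\pi_*G_a\,da\). Semistability is tested on subobjects with the induced filtration.

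\begin{cor}\label{weights}
Theorems \ref{main} and \ref{mainss} hold for the stacks of filtered objects, for every real degree \(d\).
\end{cor}

\begin{proof}
A filtered Higgs bundle is the same as a family \((\cF^b)\) in \(\cM_{\Dol}(\Sigma)\), constant over \(U'\), with jumps in \(\Gamma\) and \(\cF^{b+1}=\cF^b(1)\). The dictionary is \(\cF^b_n=G_{(b+n)/p}\). By Corollary \ref{morita} and \eqref{fiberequiv}, the rule \(E_b=\Phi_{\cW}(\cF^b)\) is an equivalence with filtered connections, and it respects subobjects. If \(\cW\) is very good, Lemma \ref{degree} gives, for every object and subobject,
\[\int_0^1\deg E_b\,db=\int_0^1\sum_{n=0}^{p-1}\deg\pi_*G_{(b+n)/p}\,db=p\int_0^1\deg\pi_*G_a\,da.\qedhere\]
\end{proof}

\section{Poles of bounded order}\label{nogosec}

We now prove Theorem \ref{nogo}. Put \(m=m_P\geq2\) and \(\partial=x^m\partial_x\).

\subsection{There are no \'etale local sections}

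The operator \(\nabla_\partial\) induces a linear endomorphism \(\phi\) of \(E|_P\). The vector field \(\partial^p\) lies in \(x\OO_{X,P}\cdot\partial\), so the \(p\)-curvature at \(P\) is \(\phi^p\). Its trace is \((\Tr\phi)^p\).

This trace is also the pullback along \(h\) of a linear function \(\ell\) on \(\cA(\fd)\). We have \(\ell\neq0\), since \(\deg\fd\geq2\) implies that \(\Omega^1_{X'}(\fd')\) has no base point at \(P'\). A section of \(h\) over a nonempty \'etale \(T\to\cA(\fd)\) would make \(\ell|_T\) a \(p\)-th power. This contradicts \(d\ell\neq0\). On the other hand, every Dolbeault candidate has the section \(C\mapsto\OO_C\). This proves (1).

\subsection{The fibers over a nodal curve}

Let \(C\) be as in (2), with normalization \(\tilde C\). The stack of rank one torsion-free sheaves of a fixed degree on \(C\) is irreducible \cite{aik}. So the fiber of a Dolbeault candidate has an irreducible connected component. We will show that \(h^{-1}(C)\) has none.

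\emph{Step 1: lattices.} The completion of \(E\in h^{-1}(C)(k)\) along \(D\) decomposes according to the points of \(C\) over \(D'\). All summands have rank one, except for a rank two summand \(\Lambda\) at the node. The two branches give \(\Lambda[1/x]=V_1\oplus V_2\). Let \(\Lambda_i\) be the projection of \(\Lambda\) to \(V_i\). The module \((\Lambda_1\oplus\Lambda_2)/\Lambda\) is a quotient of each \(\Lambda_i\), compatibly with \(\nabla_\partial\).

We claim it has length at most one. Otherwise \(\Lambda_1/x^2\simeq\Lambda_2/x^2\), compatibly with \(\nabla_\partial\). In suitable generators we would then have \(\nabla_\theta=\theta+f_i\) on \(\Lambda_i\), with \(f_1-f_2\in x^{3-m}k[[x]]\). Since \(3-m\leq1\), formula \eqref{jacobson} gives \(f_1^\sharp-f_2^\sharp\in t^{3-m}k[[t]]\). The branches of \(C\) are the graphs of \(t^{m-1}f_i^\sharp\), so they would be tangent. This proves the claim.

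Call \(E\) \emph{split} if \(\Lambda=\Lambda_1\oplus\Lambda_2\). A nonsplit \(E\) has colength one in a unique split connection.

\emph{Step 2: split connections.} Let \(\Sigma\) be the set of classes of the branches of \(C\) over \(D'\). They have the form \(v_q\) with \(e=1\), and the poles of \(q\,dx/x\) are bounded by \(\fd\). On two distinct branches over the same point of \(D'\), the values of \(\xi\) are not congruent modulo \(tk[[t]]\). So the closure of \(C|_{U'}\) in \(Z_\Sigma\) is \(\tilde C\), and it is transverse to \(\Delta\).

Let \(\cN\) be the fiber of \(\cM_{\dR}(\Sigma)\) over \(\tilde C\). By Proposition \ref{tame} and \eqref{jacobson}, it maps to \(h^{-1}(C)\), and its \(k\)-points are exactly the split connections. By Theorem \ref{main}, \(\cN\) is isomorphic to the Picard stack of the smooth stacky curve \(\tilde C\times_Z\cZ\). So its connected components \(\cN_i\) are irreducible and all have the same dimension. Only finitely many occur for each value of \(\deg E\).

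\emph{Step 3: irreducible components.} On \(\cN\), the operator \(\nabla_\partial\) acts on \((\Lambda_1\oplus\Lambda_2)/x\) by a scalar, because the two branches pass through the same point of \(C\). Let \(\mathbb{P}_i\to\cN_i\) be the \(\mathbb{P}^1\)-bundle of rank one quotients of this space. Taking the kernel of the map from \(E\) to such a quotient defines a morphism \(\mathbb{P}_i\to h^{-1}(C)\). Let \(H_i\) be the closure of its image.

The bundle \(\mathbb{P}_i\) has two sections, given by \(\Lambda_1/x\) and \(\Lambda_2/x\). As \(i\) varies, their images cover the split connections. By Step 1, the complements of the sections map bijectively onto the nonsplit connections. All these objects have only scalar automorphisms, since \(C\) is integral. So the \(H_i\) cover \(h^{-1}(C)\), are pairwise distinct, and have the same dimension. As there are finitely many in each degree, they are the irreducible components.

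\emph{Step 4: each component meets another.} The determinant residue of \(\Lambda_1\) is a regular function on \(\cN\). By \eqref{jacobson} it satisfies a fixed Artin--Schreier equation, so it is constant on each \(\cN_i\). Take \(E\in\cN_i\), and modify it at the node to \(x\Lambda_1\oplus x^{-1}\Lambda_2\). This adds \(1\) to that residue, so the result lies in some \(\cN_j\) with \(j\neq i\). The connection with lattice \(x\Lambda_1\oplus\Lambda_2\) lies in both \(H_i\) and \(H_j\). Hence no connected component of \(h^{-1}(C)\) is irreducible. This proves (2). \qed

\begin{exmp}\label{nodal}
Let \(X=\mathbb{P}^1\), \(r=2\), \(p\neq2\) and \(\deg\fd\geq4\). Choose a section \(b\) of \(\Omega^1_{X'}(\fd')^{\otimes2}\) with a double zero at \(P'\), whose remaining zeros are simple and lie outside \(D'\). Then the spectral curve \(\lambda^2=b\) satisfies the hypotheses of Theorem \ref{nogo}(2).
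\end{exmp}

\end{document}
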